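\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{T}{Theorem}[section]
\newtheorem{Cor}[T]{Corollary}
\newtheorem{TL}[T]{Lemma}
\newtheorem{Prop}[T]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[T]{Remark}
\newcommand\calo{\mathcal O}
\newcommand\op[1]{\operatorname{#1}}
\newcommand\dst{\delta_{\mathrm{st}}}

\title{Stable discriminants and wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the minimal discriminant $\delta$ of a curve over a discretely valued field, which is minus its Artin conductor, with the normalized number $\dst$ of nodes of its semistable reduction. In genus at least two we prove that $4c\le \delta-\dst\le 11c$, where $c$ is the base change conductor of the Jacobian. Both constants are optimal. The lower bound is a theorem of Tan over the complex numbers. Here it is obtained in positive and mixed characteristic, with no restriction on wild ramification. As a consequence, relatively minimal isotrivial fibred surfaces satisfy $K^2\le 8\chi$ in every characteristic.
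\end{abstract}

\tableofcontents

\section{Introduction}

The degeneration of a curve can be measured before or after semistable reduction, and one would like to know how the two measurements compare. The model case is an elliptic curve over a discretely valued field $K$ with perfect residue field. Let $\Delta$ be its minimal discriminant. Over an extension of ramification index $e$ where the curve is semistable, the special fiber has $e\max(0,-\op{ord} j)$ nodes. Since $\Delta$ is a modular form of weight $12$,
$$\op{ord}\Delta-\max(0,-\op{ord} j)=12c,$$
where $c\ge0$ is the valuation of the factor by which the N\'eron differential changes.

All three terms make sense for a smooth, projective, geometrically connected curve $C/K$ of genus $g\ge2$. They are unchanged by completion and by unramified extensions. We therefore assume throughout that the ring of integers $R$ is complete, with algebraically closed residue field $k$ of characteristic $p\ge0$. For a regular model $X$ of $C$, with special fiber $X_s$, put
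$$\delta(X)=-\op{Art}_{X/R}=\chi_{\rm top}(X_s)-\chi_{\rm top}(C_{\overline K})+\op{Sw}H^1(C_{\overline K},\mathbb Q_\ell).$$
By T. Saito's generalization of Ogg's formula \cite{Sa}, this is the order of Deligne's discriminant. We write $\delta(C)$ for its value on the minimal regular model. Let $L/K$ be an extension of degree $e$, with ring of integers $R'$, over which $C$ is semistable. Let $\mathcal A$ and $\mathcal A'$ be the N\'eron models of the Jacobians of $C$ and $C_L$. The stable discriminant and Chai's base change conductor \cite{Ch} are
$$\dst(C)=\frac{\delta(C_L)}e,\qquad c(C)=\frac1e\op{length}\frac{\op{Lie}\mathcal A'}{\op{Lie}\mathcal A\otimes R'}.$$
They do not depend on $L$, and $\delta(C_L)$ is the number of nodes of the minimal regular model of $C_L$.

For complex fibred surfaces, the effect of base change on these invariants was studied by Xiao \cite{Xi} and Tan \cite{T1,T2}. Tan attaches to a singular fiber $F$ the Chern numbers $c_2(F)=\delta-\dst$ and $c_1^2(F)=12c-c_2(F)$. He proves that they are non-negative and satisfy the local inequality of Miyaoka--Yau type
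$$c_1^2(F)\le 2c_2(F),\qquad\text{that is,}\qquad 4c\le\delta-\dst.$$
See \cite{LT} for refinements. In characteristic zero all these numbers can be read off from a normal crossings model.

Under wild ramification this is no longer so. Eriksson, Halle and Nicaise \cite{EHN} compute the tame part of $c$ from such a model and compare it with the Artin conductor. But the model determines neither the Swan conductor nor the stable reduction, whose graph can have cycles lying over a single closed point of $X$. The conductor--discriminant inequalities of \cite{OS,OSS} go in the other direction, bounding $\delta$ from above. To our knowledge it has remained open whether Tan's inequality survives wild ramification, and even whether $\dst\le\delta$ always holds. The purpose of this article is to settle both questions.

\begin{T}\label{main}
Let $C/K$ be a smooth, projective, geometrically connected curve of genus $g\ge2$. In every characteristic,
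$$4\,c(C)\ \le\ \delta(C)-\dst(C)\ \le\ 11\,c(C).$$
In particular $\dst(C)\le\delta(C)$, with equality if and only if $C$ has semistable reduction over $K$.
\end{T}

The last assertion follows from the inequalities, because $c$ vanishes exactly in the semistable case. The main point is the lower bound, which is attained by wildly ramified curves in every positive characteristic (Remark \ref{sharp}). The upper bound is easier, and we claim no novelty for it over $\mathbb C$.

For a curve over a number field $F$, let $h$ and $h_{\rm st}$ be the Faltings height and the stable Faltings height of the Jacobian. Their difference is $[F:\mathbb Q]^{-1}\sum c_{\mathfrak p}\log N\mathfrak p$, so summing over the primes gives:

\begin{Cor}
For every curve of genus at least two over $F$,
$$4(h-h_{\rm st})\le\frac1{[F:\mathbb Q]}\sum_{\mathfrak p}(\delta_{\mathfrak p}-\delta_{{\rm st},\mathfrak p})\log N\mathfrak p\le 11(h-h_{\rm st}).$$
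\end{Cor}

Over function fields we obtain an inequality proved over $\mathbb C$ by Serrano \cite{Se} and Tan \cite{T2}. It covers wild quotients of products of curves, although the Miyaoka--Yau inequality itself fails in positive characteristic.

\begin{Cor}\label{iso}
Let $S$ be a smooth projective surface over an algebraically closed field. Let $f:S\to B$ be a relatively minimal isotrivial fibration whose generic fiber is smooth and geometrically connected of genus at least two. Then $K_S^2\le 8\chi(\calo_S)$.
\end{Cor}

In Section 2 we compare Deligne's discriminants before and after base change. In Section 3 we evaluate Bloch's localized Chern class of $X$ on a semistable model. Every node contributes to it, because an exact differential has no residue. This gives $\dst\le\delta$ for all $p$, and a finer count gives the constant $4$ for $p\ne2,3$. In Section 4 the two remaining primes are treated by a separate argument, along a tower of extensions of degree $p$.

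\section{Base change and Deligne's discriminant}

We first recall some facts on determinants of cohomology. Let $\mathcal F,\mathcal G$ be bounded complexes with coherent cohomology on a model of $C$, identified over the generic fiber. Let $\pi$ be a uniformizer of $R$. We write $\chi(\mathcal F,\mathcal G)=m$ if $\det R\Gamma(\mathcal G)=\pi^m\det R\Gamma(\mathcal F)$. For sheaves $\mathcal G\subset\mathcal F$ this is $\chi(\mathcal F/\mathcal G)$, computed with lengths. For a line bundle $P$ and a vertical divisor $A$ on a regular model with relative dualizing sheaf $\omega$, Riemann--Roch reads
\begin{equation}\label{RR}
\chi(P,P(-A))=P\cdot A-\tfrac12A\cdot(A+\omega).
\end{equation}
We use two theorems on a regular model $X$.
\begin{itemize}
\item[(S)] Mumford's isomorphism on the generic fiber, which commutes with field extensions, maps $\det R\Gamma(\omega_X^2)$ onto $\pi^{\delta(X)}\det R\Gamma(\omega_X)^{\otimes13}$ \cite[Theorem 1]{Sa}.
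\item[(L)] The kernel and the cokernel of $H^1(X,\calo_X)\to\op{Lie}\mathcal A$ have the same length \cite[Theorem 3.1]{LLR}.
\end{itemize}

From now on $X$ is the minimal regular model of $C$. Let $L/K$ be any finite extension, possibly inseparable, of degree $e$ and with ring of integers $R'$. Lengths over $R$ and over $R'$ agree. Let $Y$ be a regular model of $C_L$ over $R'$ such that $C_L\to C$ extends to $\varphi:Y\to X$. Write $\omega_Y=\omega_{Y/R'}$, and define a line bundle $N$, a vertical divisor $\Gamma_Y$ and an integer $a$ by
$$N=\varphi^*\omega_X=\omega_Y(\Gamma_Y),\qquad a=\chi(\calo_X\otimes R',R\varphi_*\calo_Y).$$
Since $X$ is minimal, $N$ is nef. By (L),
\begin{equation}\label{a}
a=e\,c(C)-c(C_L).
\end{equation}

\begin{Prop}\label{comp}
For every integer $n$ and every vertical divisor $A$ on $Y$,
\begin{equation}\label{chi}
\chi\big(\omega_X^n\otimes R',R\varphi_*N^n(-A)\big)=a-\tfrac n2N\cdot\Gamma_Y+(n-\tfrac12)N\cdot A+\tfrac12A\cdot(\Gamma_Y-A).
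\end{equation}
Moreover
\begin{equation}\label{laufer}
e\,\delta(C)-\delta(Y)=12a-2N\cdot\Gamma_Y+\Gamma_Y^2.
\end{equation}
\end{Prop}

When $X\otimes R'$ is normal, $N\cdot\Gamma_Y=0$ and (\ref{laufer}) is the formula $12p_g+\Gamma^2$ of Eriksson \cite[\S4]{Er}. As there, it comes from comparing two Mumford isomorphisms.

\begin{proof}
The cone of $\calo_X\otimes R'\to R\varphi_*\calo_Y$ is supported on the curve $X_s$. So for $A=0$ the left side of (\ref{chi}) has the form $a+\beta n$. By (\ref{RR}), twisting by $-A$ adds the last two terms of (\ref{chi}). For $n=1$ and $A=\Gamma_Y$ the left side equals $a$, by duality on $X\otimes R'$ and on $Y$. Hence $\beta=-\frac12N\cdot\Gamma_Y$, which proves (\ref{chi}). Taking $n=2$ and $A=2\Gamma_Y$ gives
$$\chi(\omega_X^2\otimes R',R\varphi_*\omega_Y^2)=a+2N\cdot\Gamma_Y-\Gamma_Y^2.$$
By (S), $e\,\delta(C)-\delta(Y)$ is $13a$ minus this number.
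\end{proof}

Let $\rho:Y\to Y_0$ be the contraction to the minimal regular model of $C_L$, and put
$$H=\rho^*\omega_{Y_0},\qquad \omega_Y=H(\mathcal E),\qquad \Gamma=\Gamma_Y+\mathcal E.$$
Then $H$ is nef, $\mathcal E\ge0$, $H\cdot\mathcal E=0$ and $N=H(\Gamma)$. Each blow-up raises $\delta$ by one, so $\delta(Y)=\delta(C_L)-\mathcal E^2$. Substituting in (\ref{laufer}) gives
\begin{equation}\label{min}
e\,\delta(C)-\delta(C_L)=12a-2N\cdot\Gamma+\Gamma^2=12a-N\cdot\Gamma-H\cdot\Gamma.
\end{equation}

\begin{TL}\label{eff}
The divisor $\Gamma$ is effective.
\end{TL}

\begin{proof}
At the generic point of a component not contracted by $\varphi$, the scheme $Y$ is the normalization of the Gorenstein scheme $X\otimes R'$, and $\Gamma_Y$ is the conductor. So the negative part $\Gamma^-$ of $\Gamma$ is contracted by $\varphi$. Therefore
$$0\le H\cdot\Gamma^-=-\Gamma\cdot\Gamma^-\le(\Gamma^-)^2.$$
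The intersection form is negative definite on contracted curves, so $\Gamma^-=0$.
\end{proof}

Suppose now that $Y$ is semistable, that is, $Y_s$ is reduced and nodal. Then $a=e\,c(C)$. Let $G$ be the dual graph of $Y_s$, and $E_v$ the component attached to a vertex $v$. We identify a set of vertices with the corresponding reduced divisor. As $Y_s$ is reduced, $\rho$ is a sequence of blow-ups at smooth points of the special fibers. Thus $G$ is the dual graph $G_0$ of $Y_0$ with trees attached, and $G_0$ has $e\,\dst(C)$ edges. For $A=\sum a_vE_v$ we have
\begin{equation}\label{energy}
-A^2=\sum_{\text{edges }vw\text{ of }G}(a_v-a_w)^2.
\end{equation}
If $Z$ is a connected set of vertices meeting $G_0$, then $Z\cap G_0$ is connected and has the same arithmetic genus as $Z$. Adjunction on $Y_0$ gives
\begin{equation}\label{adj}
H\cdot Z=2p_a(Z)-2+b(Z),
\end{equation}
where $b(Z)$ is the number of edges of $G_0$ with exactly one end in $Z$.

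\begin{Prop}\label{upper}
If $Y$ is semistable, then $a\le H\cdot\Gamma$. If moreover $L/K$ is separable with different $\mathfrak D$, then $c(C)\le g\op{ord}_K\mathfrak D$.
\end{Prop}

\begin{proof}
The integer $a$ is at most the length of the cokernel of $H^1(X,\calo_X)\otimes R'\to H^1(Y,\calo_Y)$, and the target is free. Dualizing, and using $H^0(X,\omega_X)\otimes R'\subset H^0(Y,N)$, we find
$$a\le\op{length}\,H^0(Y,N)/H^0(Y,\omega_Y).$$
If $L/K$ is separable, the ramification divisor of $\varphi$ is effective. So $N\subset\omega_{Y/R}=\mathfrak D^{-1}\omega_Y$, which gives the second assertion.

For the first we use $N\subset\omega_Y(\Gamma)$. Write $\Gamma=\sum\gamma_vE_v$, and put
$$\Gamma_m=\sum\min(\gamma_v,m)E_v,\qquad Z_m=\Gamma_m-\Gamma_{m-1}\quad(m\ge1).$$
The divisor $(m-1)Y_s-\Gamma_{m-1}$ is effective and has no component in $Z_m$. Hence $\omega_Y(\Gamma_m)|_{Z_m}$ embeds in $\omega_{Z_m}$, and
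$$a\le\sum_mh^0(\omega_{Z_m})=\sum_m\sum_{Z}p_a(Z),$$
where $Z$ runs over the connected components of $Z_m$. We have $p_a(Z)\le H\cdot Z$. This is clear if $p_a(Z)=0$. Otherwise it follows from (\ref{adj}), since $p_a(Z)=1$ and $b(Z)=0$ would force $g=1$. The sum is therefore at most $H\cdot\Gamma$.
\end{proof}

After a finite separable extension, every model of $C$ is dominated by a semistable model \cite[\S2]{Li}, and hence by a regular semistable one. For such a $Y$, formula (\ref{min}), Lemma \ref{eff} and Proposition \ref{upper} give $e\,\delta(C)-\delta(C_L)\le 11a$. This is the upper bound in Theorem \ref{main}.

\section{Nodes and localized Chern classes}

Bloch's formula \cite{Bl} states that $\delta(X)=\deg c_{2,X}^{X_s}(\Omega_{X/R})$. We recall how this class is computed by blowing up \cite[\S5.1]{KS}. Define the ideal $\mathfrak j\subset\calo_X$ by requiring that the image of $\Omega_{X/R}\to\omega_X$ be $\mathfrak j\,\omega_X$. Locally $X$ is a hypersurface $F=0$ in a smooth $R$-scheme with \'etale coordinates $x,y$, and $\mathfrak j=(F_x,F_y)$. On the blow-up of $\mathfrak j$, with exceptional divisor $D$, the pullback of $\Omega_{X/R}$ is an extension of the line bundle $\omega_X(-D)$ by an invertible $\calo_D$-module. Because $X$ is regular, this module is isomorphic to $\calo(D)$ on $D_{\rm red}$. The localized Chern class thus has degree $\omega_X(-D)\cdot D$.

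In this section we choose $L$ and a regular semistable model $Y$ dominating the blow-up of $\mathfrak j$, and we write $\mathfrak j\,\calo_Y=\calo_Y(-D)$. The projection formula gives
$$e\,\delta(C)=(N-D)\cdot D.$$
Put $J=D-\Gamma=\sum j_vE_v$. We have $N\cdot D=N\cdot\Gamma+H\cdot J+\Gamma\cdot J$ and $2\,\Gamma\cdot J=D^2-\Gamma^2-J^2$. Therefore
\begin{equation}\label{key}
e\,\delta(C)=N\cdot\Gamma+H\cdot J-\tfrac12\big(D^2+\Gamma^2+J^2\big).
\end{equation}
The function $v\mapsto j_v$ is an analogue for $\varphi$ of the different function of a morphism of Berkovich curves \cite{CTT}. We need three of its properties.

\begin{TL}\label{J}
\begin{enumerate}
\item[(i)] If $v$ is a vertex of $G_0$, then $j_v\ge0$.
\item[(ii)] If $vw$ is an edge of $G_0$, then $j_v\ne j_w$.
\item[(iii)] If $v$ is a vertex of $G$ with $j_v>0$, then $N\cdot E_v\in p\mathbb Z$.
\end{enumerate}
\end{TL}

\begin{proof}
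The image of $\varphi^*\Omega_{X/R}\to\Omega_{Y/R'}\to\omega_Y$ is
$$N(-D)=\omega_Y(-J-\mathcal E).$$
So this is the subsheaf of $\omega_Y$ generated by the differentials $dh$ of local functions $h$ on $X$. In particular $J+\mathcal E\ge0$. Since $\mathcal E$ has coefficient zero on $G_0$, this proves (i).

For (ii), the completed local ring at the node is $R'[[x,y]]/(xy-\pi')$, with $\pi'$ a uniformizer of $R'$. There $\omega_Y$ is generated by $dx/x$, and $\mathcal E$ is zero. Every element has a unique expansion
$$h=h_0+\sum_{i>0}(h_ix^i+h_{-i}y^i),\qquad h_i\in R',$$
and then
$$dh=\sum_{i>0}i\,(h_ix^i-h_{-i}y^i)\,\frac{dx}x.$$
The coefficient of $dx/x$ has constant term zero. If $j_v=j_w=m$, then some $dh$ generates $\pi'^m\omega_Y$ at the node. Its coefficient is $\pi'^m$ times a unit, and so has a non-zero constant term. This is a contradiction.

For (iii), we have $N\cdot E_v=0$ if $E_v$ is contracted by $\varphi$. Otherwise $j_v>0$ implies that every $dh$ restricts to zero at the generic point of $E_v$. Then $E_v\to\varphi(E_v)$ is inseparable, so $p>0$ and $p$ divides its degree. The projection formula finishes the proof.
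\end{proof}

\begin{T}\label{weak}
In every characteristic, $\dst(C)\le\delta(C)$.
\end{T}

\begin{proof}
The first two terms of (\ref{key}) are non-negative by Lemma \ref{eff} and Lemma \ref{J}(i), since $H\cdot E_v=0$ outside $G_0$. Along an edge of $G_0$ the coefficient of $J$ changes. As $D=\Gamma+J$, so does the coefficient of $D$ or that of $\Gamma$. By (\ref{energy}), the last term of (\ref{key}) is at least the number of edges of $G_0$.
\end{proof}

\begin{T}\label{large}
If $p\ne2,3$, then $4c(C)\le\delta(C)-\dst(C)$.
\end{T}

\begin{proof}
Let $n_0=e\,\dst(C)$ be the number of edges of $G_0$. From (\ref{min}) and (\ref{key}) we get
\begin{equation}\label{defect}
3\big(e\,\delta(C)-n_0-4a\big)=2H\cdot J-D^2-J^2-2n_0.
\end{equation}
We distribute the right side over the level sets of $j$. Write $D=\sum d_vE_v$. For an integer $m\ge1$, let $Z$ be a connected component of the subgraph of $G$ spanned by the vertices with $j_v\ge m$. To an edge $\epsilon=vw$ with $v\in Z$ and $w\notin Z$ attach the numbers
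$$t_\epsilon=j_v-j_w\ge1,\qquad s_\epsilon=d_w-d_v,\qquad \mu_\epsilon=\frac{s_\epsilon^2+t_\epsilon^2-\eta_\epsilon}{t_\epsilon},$$
where $\eta_\epsilon=2$ if $\epsilon$ lies in $G_0$ and $\eta_\epsilon=0$ otherwise. Put
$$W(Z)=2H\cdot Z+\sum_\epsilon\mu_\epsilon,$$
the sum being over the edges leaving $Z$.

By Lemma \ref{J}(i), $\sum_{m,Z}H\cdot Z=H\cdot J$. By (i) and (ii), each edge of $G_0$ occurs for exactly $t_\epsilon\ge1$ values of $m$. Any other edge $vw$ occurs at most $|j_v-j_w|$ times, with $\mu_\epsilon>0$. So by (\ref{energy}) the right side of (\ref{defect}) is at least $\sum_{m,Z}W(Z)$. It suffices to prove $W(Z)\ge0$.

Since $N=H(D-J)$, we have
\begin{equation}\label{NZ}
N\cdot Z=H\cdot Z+\sum_\epsilon(s_\epsilon+t_\epsilon).
\end{equation}
The small values of $\mu_\epsilon$ are as follows.
\begin{itemize}
\item An edge of $G_0$ has $\mu_\epsilon=-1$ if $(t_\epsilon,s_\epsilon)=(1,0)$, and we then call it negative. It has $\mu_\epsilon=0$ if $(t_\epsilon,s_\epsilon)=(1,\pm1)$, and $\mu_\epsilon\ge1$ in all other cases.
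\item An edge outside $G_0$ has $\mu_\epsilon=1$ if $(t_\epsilon,s_\epsilon)=(1,0)$, and $\mu_\epsilon\ge2$ in all other cases.
\end{itemize}

Suppose that $W(Z)<0$. Then $0\le 2H\cdot Z<b(Z)$, and by (\ref{adj}) the pair $(b(Z),H\cdot Z)$ is $(3,1)$ or $(2,0)$. This leaves three possibilities, in each of which (\ref{NZ}) computes $N\cdot Z$.
\begin{itemize}
\item $b(Z)=3$, all three edges are negative, and no other edge leaves $Z$. Then $N\cdot Z=4$.
\item $b(Z)=2$, one edge is negative, the second has $\mu_\epsilon=0$, and no other edge leaves $Z$. Then $N\cdot Z$ is $1$ or $3$.
\item $b(Z)=2$, both edges are negative, and at most one other edge leaves $Z$, with $\mu_\epsilon=1$. Then $N\cdot Z$ is $2$ or $3$.
\end{itemize}
But $N\cdot Z\in p\mathbb Z$ by Lemma \ref{J}(iii). This is impossible when $p=0$ or $p\ge5$.
\end{proof}

\begin{remark}\label{sharp}
Both constants in Theorem \ref{main} are optimal. Let $R=k[[\pi]]$, and let $L/K$ be a non-trivial Galois extension whose group also acts freely on a smooth curve $C_0/k$ of genus $g\ge2$. The group $\mathbb Z/p$ is allowed. The diagonal quotient $X$ of $Y=C_0\otimes_kR'$ is a minimal regular model, and $\varphi$ is \'etale. So $J=0$, $n_0=0$, and $D$ is a positive multiple of $Y_s$. Formula (\ref{defect}), which holds for all $p$, gives $\delta=4c>0$.

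At the other end, suppose $p\ne2,3$ and that the only singularity of $X_s$ is a cusp $y^2=x^3+\pi$. Then $\delta=2$ and $\dst=c=1/6$.
\end{remark}

\section{Case of residue characteristic two and three}

For small $p$ we exploit the fact that an extension of degree $p$ has small degree. The following statement holds in every characteristic.

\begin{T}\label{small}
If $L/K$ has degree $e\le3$, then
$$\delta(C_L)-4c(C_L)\le e\big(\delta(C)-4c(C)\big).$$
\end{T}

Call a torsion-free coherent sheaf $M$ on $X$ \emph{generically trivial} if $M|_C=\calo_C\otimes_KV$ for a vector space $V$. Choose a lattice $\Lambda\subset V$ and put
$$q(M)=\tfrac12\big(\chi(\calo_X\otimes\Lambda,M)+\chi(\omega_X\otimes\Lambda,\omega_X\otimes M)\big).$$
This is independent of $\Lambda$, because $\chi(\calo_{X_s})+\chi(\omega_X|_{X_s})=0$. Since $H^0(C,\calo_C)=K$, kernels and images of maps between such sheaves are generically trivial, and $q$ is additive in exact sequences.

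In rank one we have $M\simeq\mathfrak a\,\calo_X(-A)$, with $A$ vertical and $\mathfrak a$ an ideal of finite colength. By (\ref{RR}),
\begin{equation}\label{rankone}
q(M)=-\tfrac12A^2+\op{length}(\calo_X/\mathfrak a)\ge0.
\end{equation}
In general a complete flag in $V$ filters $M$ with generically trivial quotients of rank one. Hence $q(M)\ge0$ always.

\begin{TL}\label{sym}
Let $M$ be generically trivial of rank $e$, and let $S$ be $\op{Sym}^2M$ modulo torsion. Then $q(S)\le(2e+2)\,q(M)$.
\end{TL}

\begin{proof}
Choose an ordered basis of $V$, and let $I_i=\mathfrak a_i\calo_X(-A_i)$ be the graded pieces of $M$. The intersection form is negative semi-definite, so $-(A_i+A_j)^2\le-2A_i^2-2A_j^2$. Together with (\ref{rankone}) and Lemma \ref{lech} in the appendix, this gives
$$q(I_iI_j)\le2q(I_i)+2q(I_j).$$
Filter $S$ by the lexicographic order on the monomial basis of $\op{Sym}^2V$. The graded piece of index $(i,j)$ contains $I_iI_j$, since leading coefficients multiply. It equals $I_iI_j$ away from the finitely many points where some $\mathfrak a_l$ is non-trivial, because there the filtration of $M$ splits locally. Hence
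$$q(S)\le\sum_{i\le j}q(I_iI_j)\le(2e+2)\sum_iq(I_i).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $Y$ be the minimal desingularization of the normalization of $X\otimes R'$. Put
$$u=a-\tfrac14N\cdot\Gamma_Y,\qquad M_r=\varphi_*\calo_Y(-r\Gamma_Y)\quad(r=1,2).$$
The sheaves $M_r$ are generically trivial, with $V=L$. On a resolution of a normal surface, the first direct image of $\omega\otimes P$ vanishes whenever $P$ has non-negative degree on the exceptional curves \cite[Theorem 10.4]{Ko}. This applies to $P=\calo_Y$ and, by minimality, to $P=\omega_Y$. Thus $R^1\varphi_*\calo_Y(-r\Gamma_Y)=0$. Averaging (\ref{chi}) over $n=0$ and $n=1$, we obtain
$$q(M_1)=u,\qquad q(M_2)=u-\Gamma_Y^2.$$
In particular $u\ge0$.

Let $S$ be $\op{Sym}^2M_1$ modulo torsion. Multiplication defines a map $S\to M_2$. It is surjective wherever $\varphi$ is finite, so its image $M'$ has finite colength in $M_2$. Its kernel has $q\ge0$. By Lemma \ref{sym},
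$$u-\Gamma_Y^2=q(M_2)\le q(M')\le q(S)\le(2e+2)u.$$
Now (\ref{laufer}) gives
$$e\,\delta(C)-\delta(Y)-4a=8u+\Gamma_Y^2\ge(7-2e)u\ge0.$$
We conclude by (\ref{a}) and the inequality $\delta(C_L)\le\delta(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the lower bound for $p\in\{2,3\}$ remains. Choose a compatible system of roots of $\pi$, let $K_n=K(\pi^{1/p^n})$, and put
$$\delta_n=p^{-n}\delta(C_{K_n}),\qquad c_n=p^{-n}c(C_{K_n}).$$
By Theorem \ref{small}, the sequence $\delta_n-4c_n$ is non-increasing. By Theorem \ref{weak} over $K_n$, we have $\delta_n\ge\dst(C)$. Hence
$$\delta(C)-4c(C)\ge\dst(C)-4c_n,$$
and it is enough to show that $c_n\to0$.

Let $L/K$ be a finite separable extension over which $C$ is semistable, and let $\mathfrak D_n$ be the different of $LK_n/K_n$. The proof of Proposition \ref{upper} gives $c_n\le g\op{ord}_K\mathfrak D_n$. Indeed, for this bound it uses only that $H^1(Y,\calo_Y)$ is free. That holds for every regular model $Y$ of $C_{LK_n}$, since blowing up a closed point does not change $H^1(\calo)$.

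The completion of $K_\infty=\bigcup K_n$ is perfectoid. By the almost purity theorem for such fields \cite[\S6.6]{GR}, the traces of integers of $LK_\infty$ fill the maximal ideal of $K_\infty$. So for every $\varepsilon>0$ and all large $n$, some integer of $LK_n$ has a trace to $K_n$ of valuation at most $\varepsilon$. An element of $K_n$ that divides $\mathfrak D_n$ divides all these traces. Hence $\op{ord}_K\mathfrak D_n<\varepsilon+p^{-n}$, and $c_n\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iso}]
Let $g$ and $b$ be the genera of the generic fiber and of $B$. Put
$$\chi_f=\deg\det Rf_*\calo_S=\chi(\calo_S)-(g-1)(b-1),\qquad K_f^2=K_S^2-8(g-1)(b-1).$$
By (S) and Riemann--Roch, $12\chi_f=K_f^2+\sum_{x\in B}\delta_x$. Over a finite separable cover of $B$ the relatively minimal model of $f$ is a product, for which $\chi_f$ vanishes. So (\ref{a}) gives $\chi_f=\sum_xc_x$. By Theorem \ref{main}, $\sum_x\delta_x\ge4\chi_f$. Therefore $K_f^2\le8\chi_f$, which is the assertion.
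\end{proof}

\begin{remark}
Over $\mathbb C$, Tan also proves $\delta(C_L)\le[L:K]\,\delta(C)$ for every finite extension $L$. Our results give this in all characteristics when $C_L$ is semistable, and when $L/K$ is a tower of extensions of degree at most three. We do not prove it for the other extensions.
\end{remark}

\appendix

\section{Colength of a product of ideals}

The following estimate was used in Lemma \ref{sym}. The reduction to monomial ideals goes back to Lech \cite{Le}.

\begin{TL}\label{lech}
Let $\mathfrak a,\mathfrak b$ be ideals of finite colength in a regular local ring $A$ of dimension two. Then
$$\op{length}(A/\mathfrak{ab})\le2\op{length}(A/\mathfrak a)+2\op{length}(A/\mathfrak b).$$
\end{TL}

\begin{proof}
Pass to the associated graded ring, a polynomial ring in $x,y$, and then to initial ideals for a monomial order. Both steps preserve colengths, and the initial ideal of a product contains the product of the initial ideals. We may therefore assume that $\mathfrak a$ and $\mathfrak b$ are monomial.

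Let $\alpha_i$ and $\beta_i$ be the least exponents with $x^iy^{\alpha_i}\in\mathfrak a$ and $x^iy^{\beta_i}\in\mathfrak b$. The two colengths are $\sum\alpha_i$ and $\sum\beta_i$. The product contains $x^{2i}y^{\alpha_i+\beta_i}$ and $x^{2i+1}y^{\alpha_i+\beta_i}$ for all $i\ge0$, so its colength is at most $2\sum(\alpha_i+\beta_i)$.
\end{proof}

\end{document}
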